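\documentclass[12pt, reqno]{amsart}
\usepackage{fullpage}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\hh}{\hat{h}}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\Rea}{\operatorname{Re}}

\title[Lehmer's problem over function fields]{Lehmer's problem over complex function
fields for abelian varieties with a fiber of small toric rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

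\begin{document}

\begin{abstract}
Let $A$ be a geometrically simple abelian variety of dimension $g$ over the function
field of a complex curve, with a place of toric rank $r \geq 1$. We prove that a
non-torsion point of degree $D$ has N\'eron--Tate height at least $D^{-3r/g-o(1)}$.
This establishes Lehmer's conjecture for $A$ whenever $r<g/3$, and it gives the
exponent conjectured by David and Hindry up to the factor $3r$. No hypothesis is made
on the size of the monodromy group or on the endomorphisms of $A$, and there is a
version for non-simple varieties. The proof produces many conjugates of a small point
by continuing it analytically around the degenerate fibers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A point of small positive height on an abelian variety must have large degree, and
Lehmer's problem asks how large. Let $A$ be an abelian variety of dimension $g$ over a
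field $K$ with a product formula, and let $\hh$ be the N\'eron--Tate height of a
symmetric ample line bundle. When $K$ is a function field, assume that $A$ has no
isotrivial factor. \textit{Lehmer's conjecture} for $A$ predicts a constant $c>0$ with
\begin{equation}\label{eq:lehmer}
 \hh(P) \geq c \, \deg(P)^{-1}
\end{equation}
for all non-torsion $P \in A(\Kbar)$, where $\deg(P)=[K(P):K]$. Call $P$
\textit{generating} if it lies in no proper algebraic subgroup of $A_{\Kbar}$. For
generating points, David and Hindry \cite{DH}, working over number fields, conjectured
the stronger bound $\hh(P)\geq c \deg(P)^{-1/g}$. The division points of a fixed point
show that this exponent cannot be improved.

In this article $K=\CC(B)$ is the function field of a smooth projective complex curve
$B$. The \textit{toric rank} of $A$ at a place $v$ is the dimension of the maximal torus
in the special fiber at $v$, after a base change that makes the reduction semistable. It
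lies between $0$ and $g$. For the Jacobian of a curve, it is the first Betti number of
the dual graph of the stable reduction. If all toric ranks vanish, then
$\deg(P)\hh(P)$ has bounded denominator and \eqref{eq:lehmer} is immediate. So the
problem concerns degenerating varieties.

\begin{thm}\label{thm:simple}
Let $A/K$ be a geometrically simple abelian variety of dimension $g$ having a place of
toric rank $r\geq1$, and put $m=\lceil 2g/r\rceil$. For every $\theta>0$ there is a
constant $c>0$ such that
\[
 \hh(P)\geq c\,\deg(P)^{-6/m-\theta}
\]
for all non-torsion $P\in A(\Kbar)$. In particular, Lehmer's conjecture holds for $A$
if $r<g/3$.
\end{thm}

This is a special case of Theorem~\ref{thm:main}, where $A$ need not be simple. We do
not prove either conjecture in full. Degenerating simple varieties all of whose positive
toric ranks are at least $g/3$ are not covered by the last assertion, and the exponent
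$6/m\leq 3r/g$ is always larger than $1/g$.

Let us recall the earlier results. Over number fields, Masser \cite{Mas} proved a lower
bound polynomial in the degree, with an exponent that grows with $g$. David and Hindry
\cite{DH} reached the exponent $1/g+\theta$ for varieties with complex multiplication.
For elliptic curves with non-integral $j$-invariant, Hindry and Silverman \cite{HS}
obtained $2+\theta$ by exploiting a place of multiplicative reduction. Over function
fields, Silverman \cite{Sil} obtained the exponent $2$ for elliptic curves, and Looper
and Silverman \cite{LS} proved an analogue for a part of the height on certain abelian
surfaces. Looper \cite{Loo} gave a polynomial bound for geometrically simple varieties
over product formula fields, again with an exponent that grows with $g$. The recent work
of Looper and Yap \cite{LY} concerns uniformity in $A$. We know of no published proof of
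\eqref{eq:lehmer} for a degenerating simple abelian variety of dimension greater than
one.

Our proof views the conjugates of $P$ as a finite subset of a real torus
$\RR^{2g}/\ZZ^{2g}$, through Betti coordinates. If $P$ is small, this set is almost
invariant under monodromy. The corresponding exact statement, for height zero, underlies
the work of Gao/Habegger \cite{GH} and Cantat/Gao/Habegger/Xie \cite{CGHX} on the
geometric Bogomolov conjecture. Winding repeatedly around a degenerate fiber moves a
conjugate along an approximate arithmetic progression, in a direction spanned by
vanishing cycles. Progressions of $n$ well separated terms in $m$ independent directions
yield about $n^m$ conjugates. The separation can fail only if many conjugates are close
to torsion points of small order. This alternative resembles the one found by
Bourgain/Furman/Lindenstrauss/Mozes \cite{BFLM} for random walks on tori, although we do
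not use their theorem. We exclude the torsion case by means of the positivity of the
Hodge bundle.

Section~\ref{sec:betti} sets up the Betti coordinates and estimates the effect of
analytic continuation. Section~\ref{sec:torsion} shows that few conjugates of a small
point are close to torsion. We prove the main theorem in section~\ref{sec:proof} and
give applications in section~\ref{sec:cor}. An elementary lemma on rational
approximation is deferred to section~\ref{sec:app}.

\section{Betti Coordinates over Function Fields}\label{sec:betti}

\subsection{Notation and Terminology}

\subsubsection{}
A finite extension of $K$ multiplies heights by a constant and does not increase
degrees, so it is enough to prove our inequalities after such an extension. We therefore
assume that $A$ is semistable and that the Zariski closure of its monodromy group is
connected.

Let $S\subset B$ be a finite set containing the places of bad reduction, put
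$B^\circ=B\smallsetminus S$, and let $\cA\to B^\circ$ be the abelian scheme extending
$A$. The ample line bundle gives an alternating form $\psi$ on
$H_1(\cA_t,\RR)=\operatorname{Lie}\cA_t$ and the \textit{Hodge norm}
$\|z\|^2=\psi(z,iz)$. Fix a small closed coordinate disc $U\subset B^\circ$. Let
$\Lambda$ be the lattice $H_1(\cA_t,\ZZ)$ for $t\in U$, let
$\Gamma\subset \operatorname{GL}(\Lambda)$ be the monodromy group, and put
\[
 V=\Lambda\otimes\QQ,\qquad \Lambda^*=\operatorname{Hom}(\Lambda,\ZZ),\qquad
 \TT=V_\RR/\Lambda .
\]
We fix a Euclidean norm $|\cdot|$ on $V_\RR$ and write $\dist$ for the induced distance
on $\TT$. The distance from $\alpha\in\RR$ to the nearest integer is
$\langle\alpha\rangle$.

\subsubsection{}
A \textit{multisection of degree $D$} consists of a connected smooth projective curve
$C$, a morphism $\pi:C\to B$ of degree $D$, and a point $P\in A(\CC(C))$. Every point of
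$A(\Kbar)$ defines a multisection of degree $\deg(P)$. Locally on
$C^\circ=\pi^{-1}(B^\circ)$, a flat trivialization of homology turns $P$ into a real
analytic map $x$ to $\TT$, its \textit{Betti coordinate}. The measure
$\|\nabla x\|^2$ on $C^\circ$, formed with the Hodge norm, is independent of the
trivialization and of the holomorphic coordinate. Up to a constant factor it is the
pullback by $P$ of the Betti form. The integral of this pullback computes the
N\'eron--Tate height relative to $\CC(C)$; see \cite[Thm.~B]{GV}, applied to
multiplication by $2$. Thus
\begin{equation}\label{eq:energy}
 \hh(P)\leq\eps^2 \quad\Longrightarrow\quad \int_{C^\circ}\|\nabla x\|^2\ll D\eps^2 .
\end{equation}
Here and below, implied constants may depend on $A$ and on fixed auxiliary choices, such
as a path or an element of $\Gamma$. They never depend on the multisection.

Put $\Omega=\pi^{-1}(U)$, with the probability measure $\mu$ proportional to the
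pullback of Lebesgue measure. The Betti coordinate is a well-defined map
$x:\Omega\to\TT$. A \textit{sheet permutation} is a measurable bijection of $\Omega$,
defined almost everywhere, that commutes with $\pi$. It preserves $\mu$.

\subsection{Local Monodromy}

For $v\in S$ the local monodromy has the form $1+N$, where $N^2=0$ and the rank of $N$
is the toric rank $r_v$. Given $\Sigma\subset S$, let
$\cN\subset\operatorname{End}(\Lambda)$ be the set of all these $N$, for all
$v\in\Sigma$ and all paths from $U$ to $v$. It is stable under conjugation by $\Gamma$.

\begin{lem}\label{lem:hodge}
Suppose that no nonzero abelian subvariety of $A$ has good reduction at all places of
$\Sigma$.
\begin{enumerate}
\item[(i)] We have $V=\sum_{N\in\cN}\im N$.
\item[(ii)] Every subspace of $V$ stable under $\cN$ is the rational homology of an
abelian subvariety of $A$ defined over $K$.
\end{enumerate}
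\end{lem}

\begin{proof}
The Zariski closure of $\Gamma$ is semisimple and is normalized by the Mumford--Tate
group of every fiber \cite[\S4.2]{Del}, \cite[\S5]{And}. The span $\mathfrak g$ of $\cN$
is an ideal in its Lie algebra. So $\mathfrak g$ is semisimple, and at each point of
$B^\circ$ every simple factor of $\mathfrak g_\CC$ is graded by Hodge type.

It follows that $V^{\mathfrak g}$ defines a subvariation of Hodge structure, hence an
abelian subvariety. Its local monodromy at $\Sigma$ is trivial, so it is zero by
hypothesis. Since $V^{\mathfrak g}$ is the $\psi$-orthogonal complement of
$\sum\im N$, this proves (i).

We claim that $\mathfrak b^{-1,1}\neq0$ for every simple factor $\mathfrak b$ of
$\mathfrak g_\CC$. Otherwise $\mathfrak b^{1,-1}=0$ too, by duality for the Killing form.
The real points of $\mathfrak b+\overline{\mathfrak b}$ then preserve the Hodge norm,
and form a compact factor of $\mathfrak g_\RR$. Nilpotent elements project to zero in
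such a factor. This is impossible, as they span $\mathfrak g$.

Let $\mathfrak c$ be the commutant of $\mathfrak g$ in $\operatorname{End}(V)$, a
subvariation of Hodge structure, and let $X\in\mathfrak c^{-1,1}$. The set
$\{X'\in\mathfrak b: XX'=0\}$ is an ideal of $\mathfrak b$. It contains
$\mathfrak b^{-1,1}$, because $\operatorname{End}(V)$ has no part of type $(-2,2)$.
Hence $X\mathfrak g=0$, and $X=0$ by (i). Therefore $\mathfrak c$ has type $(0,0)$
everywhere. The group $\Gamma$ preserves a lattice and a definite form in $\mathfrak c$,
so it acts through a finite group, and thus trivially by connectedness. By
semisimplicity, an $\cN$-stable subspace is the image of an idempotent of $\mathfrak c$.
We have shown that this idempotent is a flat morphism of Hodge structures, which gives
(ii).
\end{proof}

\subsection{Coordinates near a Degenerate Fiber}\label{sec:cusp}

Fix $v\in S$ and a local coordinate $t=e^{2\pi i\tau}$ at $v$, with $\tau=u+iy$. Choose
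a rational symplectic basis, for a multiple of $\psi$, adapted to $N$ and such that the
lattice has integer coordinates $(a,b)\in\ZZ^g\times\ZZ^g$. The real vector $(a,b)$
corresponds to the point $w=a+Z b$ of $\CC^g=\operatorname{Lie}\cA_t$. By the nilpotent
orbit theorem \cite{Sch}, the period matrix has the form
\[
 Z=\tau\diag(M,0)+Z_0(t).
\]
Here $M$ is positive definite of size $r_v$, the matrix $Z_0$ is holomorphic at $t=0$,
and the lower right block of $\Ima Z_0(0)$ is positive definite. The coordinates $w$
extend $\operatorname{Lie}\cA$ to a vector bundle $\mathfrak a$ on $B$, whose dual is
the Hodge bundle.

Write $a=(a_1,a_2)$ and $b=(b_1,b_2)$ according to the blocks, and put $Y=\Ima Z$. Up to
sign, $N$ sends $(a,b)$ to $((Mb_1,0),0)$. The Hodge norm of $z=(a,b)$ is given, up to
a constant factor, by
$\|z\|^2=Y^{-1}[a+(\Rea Z)b]+Y[b]$, where $Y[b]={}^t b\,Yb$. We rescale $t$ so that all
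asymptotic estimates hold for $y\geq1$, and so that the regions $y\geq1$ attached to
different places are disjoint. We call them the \textit{cusps}. In a cusp, $Y$ is
comparable to $\diag(y,1)$, and so
\begin{equation}\label{eq:normb}
 |b_1|\ll y^{-1/2}\|z\|,\qquad |b_2|\ll\|z\|,\qquad |b_1|\ll y^{-1}|w|,\qquad
 |b_2|\ll|w| .
\end{equation}
For the last two we used $b=Y^{-1}\Ima w$. On the strip $0\leq u\leq2$, identified
with $V_\RR$ along a fixed path from $U$, we also have
\begin{equation}\label{eq:norm}
 |z|\ll y^{1/2}\|z\|,\qquad |Nz|\ll y^{-1/2}\|z\| .
\end{equation}

Now let $x=(a,b)$ be the Betti coordinate of a multisection. Above the cusp, $b$ is
single-valued modulo $\ZZ^g$. There we take $\nabla$ and $\Delta$ with respect to
$(u,y)$, and integrals with respect to the pullback of $du\,dy$ to $C$. Note that $\pi$
may have arbitrarily many branch points inside the cusp.

\begin{lem}\label{lem:harmonic}
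Suppose $\hh(P)\leq\eps^2$, and let $\ell$ be one of the coordinates of $b_1$. Then
$e=y\Delta\ell+2\partial_y\ell$ satisfies $\int_{y\geq1}|e|\ll D\eps$.
\end{lem}

\begin{proof}
Locally, both $Y$ and $\Ima w=Yb$ are harmonic. Therefore
\[
 \Delta b=-2Y^{-1}(\partial_uY\,\partial_ub+\partial_yY\,\partial_yb).
\]
The matrices $\partial_uY$ and $\partial_yY-\diag(M,0)$ are $O(e^{-2\pi y})$, and the
upper left block of $Y^{-1}$ is $y^{-1}M^{-1}+O(y^{-2})$. With \eqref{eq:normb} this
gives
\[
 |e|\ll y^{-1}|\nabla b_1|+ye^{-2\pi y}|\nabla b|\ll y^{-3/2}\|\nabla x\| .
\]
Apply the Cauchy--Schwarz inequality and \eqref{eq:energy}.
\end{proof}

\subsection{Transport of Conjugates}

The next lemma expresses the almost invariance of the conjugates. In part (ii),
iterating a fixed loop $n$ times would produce an error $n^2\eps$. We save a factor of
nearly $n$ by winding at depth $y\asymp n$ in the cusp.

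\begin{lem}\label{lem:transport}
Consider a multisection with $\hh(P)\leq\eps^2$.
\begin{enumerate}
\item[(i)] For $\gamma\in\Gamma$ there is a sheet permutation $\sigma$ with
\[
 \int_\Omega\dist(x\circ\sigma,\gamma x)^2\,d\mu\ll_\gamma\eps^2 .
\]
\item[(ii)] For $N\in\cN$ and $n\geq2$ there is a sheet permutation $\sigma$ such that,
for $1\leq j\leq n$,
\[
 \int_\Omega\dist(x\circ\sigma^j,\,x+jNx)^2\,d\mu\ll_N n^2\eps^2\log n .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi_s:U\to B^\circ$, $0\leq s\leq1$, be a smooth family of embeddings starting at
the inclusion. For almost every $t\in U$, the path $s\mapsto\phi_s(t)$ avoids the branch
points of $\pi$, and so it lifts uniquely from each point above $t$. Along the lift, the
Betti coordinate changes by $\int dx$. The Cauchy--Schwarz inequality, the change of
variables $t\mapsto\phi_s(t)$ and \eqref{eq:energy} show that this change has norm
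$O(\eps)$ in $L^2(\mu)$. For (i), choose the family so that $\phi_1$ is the inclusion
and the resulting loops have monodromy $\gamma$. Their lifts define $\sigma$.

For (ii), let the family follow a path that defines $N$, with $\phi_1(U)$ inside the
square $0<u<1$, $1<y<2$ of the corresponding cusp. By \eqref{eq:energy} there is
$y_1\in[2n,4n]$ such that the circle $y=y_1$ contains no branch point and
\begin{equation}\label{eq:horo}
 \frac1D\int_{y=y_1}\|\nabla x\|^2\,du\ll\frac{\eps^2}{n}.
\end{equation}
Starting from $t\in U$, travel to $\phi_1(t)$, ascend vertically to height $y_1$, go once
around the circle, and return by the same route. Orient the circle so that the monodromy
is $1+N$. The lifts of these loops define $\sigma$, and $\sigma^j$ is obtained by going
$j$ times around the circle.

The difference $x\circ\sigma^j-(1+jN)x$ is a sum of integrals $\int(1+kN)\,dx$ with
$0\leq k\leq j$. There is one for each piece of the lifted path: two paths between $U$
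and the cusp, two vertical segments, and $j$ turns. In the cusp, each piece is computed
in the coordinates of the strip $0\leq u\leq2$. For $y\leq4n$, \eqref{eq:norm} gives
\[
 |(1+kN)z|\ll n\,y^{-1/2}\|z\| .
\]
As the starting point runs through a fiber of $\pi$, each piece runs once through the
lifts of the underlying path. So we may estimate the pieces separately in $L^2(\mu)$.
The first two contribute $O(n\eps)$. Each turn contributes $O(\eps)$, by
\eqref{eq:horo}. On a vertical segment the integral is
\[
 \ll n\Big(\int_1^{4n}\frac{dy}{y}\Big)^{1/2}\Big(\int\|\nabla x\|^2\,dy\Big)^{1/2}.
\]
The abscissa of $\phi_1(t)$ has bounded density as $t$ varies in $U$, so
\eqref{eq:energy} bounds this contribution by $O(n\eps\sqrt{\log n})$. Summing the
pieces proves (ii).
\end{proof}

\section{Small Points and Torsion}\label{sec:torsion}

The conjugates of a torsion point are exactly invariant under monodromy, so
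Lemma~\ref{lem:transport} alone cannot bound the degree from below. This section shows
how the hypothesis that $P$ is not torsion enters.

\subsection{Energy near Rational Values}

In a cusp, the height controls the integral of $y|\nabla b_1|^2$. Near torsion points we
shall need the larger weight $y^2$.

\begin{lem}\label{lem:tube}
Suppose $\hh(P)\leq\eps^2$. Let $R\geq1$ and $\delta\geq\eps$, with $4\eps<R^{-2}$. In a
cusp, let $\ell$ be a coordinate of $b_1$, and let $\nu$ be the difference between $\ell$
and the nearest fraction of denominator at most $R$. Then
\[
 \int_{y\geq1,\ y|\nu|<\delta}y^2|\nabla\ell|^2\ll D\delta\eps .
\]
\end{lem}

\begin{proof}
Put $y_0=\delta/\eps\geq1$. The range $y\leq2y_0$ contributes $O(y_0D\eps^2)$ by
\eqref{eq:normb} and \eqref{eq:energy}, as required.

Let $f(h)=(h^2+\delta^2)/2\delta$ for $|h|\leq\delta$ and $f(h)=|h|$ otherwise. For
$y\geq y_0$, define
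\[
 G=\begin{cases} f(y\nu)-y\nu^2/4\eps, & |\nu|\leq2\eps,\\
 \eps y, & |\nu|\geq2\eps. \end{cases}
\]
Distinct fractions of denominator at most $R$ are more than $4\eps$ apart, and the two
expressions agree to first order at $|\nu|=2\eps$. So $G$ has locally Lipschitz first
derivatives on $C^\circ$, and $|G|\ll\eps y$. It is harmonic where $|\nu|>2\eps$. Where
$|\nu|<2\eps$, we have, with $e$ as in Lemma~\ref{lem:harmonic},
\[
 \Delta G=f''(y\nu)\,|\nabla(y\nu)|^2-\frac{y}{2\eps}|\nabla\ell|^2
 +\Big(f'(y\nu)-\frac{\nu}{2\eps}\Big)e .
\]

Given $y_2>2y_0$, choose a smooth function $0\leq\varphi(y)\leq1$ supported in
$[y_0,2y_2]$, equal to $1$ on $[2y_0,y_2]$, and with $|\varphi''|\ll y^{-2}$. Then
$\int\varphi\,\Delta G=\int\varphi''G\ll D\eps$. The second and third terms of
$\Delta G$ have $L^1$-norm $O(D\eps)$, by \eqref{eq:energy}, \eqref{eq:normb} and
Lemma~\ref{lem:harmonic}. Letting $y_2\to\infty$, we obtain
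\[
 \frac1\delta\int_{y\geq2y_0,\ y|\nu|<\delta}|\nabla(y\nu)|^2\ll D\eps .
\]
Finally $y|\nabla\ell|\leq|\nabla(y\nu)|+|\nu|$, and the integral of $\nu^2$ over the
same set is at most $D\delta^2/y_0=D\delta\eps$.
\end{proof}

\subsection{Repulsion from Torsion Points}

Let $\TT_R\subset\TT$ be the set of torsion points of order at most $R$.

\begin{prop}\label{prop:repulsion}
Assume $V=\sum_{N\in\cN}\im N$. There is $c>0$ with the following property. If $R\geq1$
and $0<\eps\leq cR^{-2}$, then every non-torsion multisection with $\hh(P)\leq\eps^2$
satisfies
\[
 \mu\{\dist(x,\TT_R)\leq\eps\}\ll\frac{1}{\log(1/\eps R^2)} .
\]
\end{prop}

\begin{proof}
\textbf{Step 1} (A negatively curved metric). The Hodge bundle is the direct sum of an
ample bundle and a flat bundle, the latter coming from a unitary direct summand of the
complex local system \cite[4.10]{Kol}; see also \cite{VZ}. Unipotent monodromy acts
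trivially on a unitary summand, so our assumption excludes one. Thus the Hodge bundle is
ample. An ample bundle on a curve has a smooth metric with Griffiths positive curvature
\cite{CF}. Give $\mathfrak a$ the dual metric, also written $|\cdot|$. In a cusp it is
comparable to the Euclidean norm of $w$. There is a smooth positive area form $\beta$
on $B$ such that
\begin{equation}\label{eq:curv}
 \Delta\log|w|\geq\pi^*\beta
\end{equation}
as measures, for every nonzero local holomorphic section $w$ of $\pi^*\mathfrak a$.

\textbf{Step 2} (The displacement from torsion). The norms of the nonzero periods of
the fibers $\cA_t$ are bounded below on $B^\circ$. In a cusp this follows from
\eqref{eq:normb} if $b\neq0$, and from $w=a$ if $b=0$; elsewhere it follows by
compactness. Hence distinct logarithms of torsion points of order at most $R$ are at
least $3\delta_0$ apart, where $\delta_0=c_0R^{-2}$ for a constant $c_0>0$.

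Let $C'\subset C^\circ$ be the open set on which $P$ can be written as a torsion point
of order at most $R$ plus $\exp(w)$, with $|w|<\delta_0$. The vector $w$ is unique and
holomorphic on $C'$. Its zeros are isolated, since $C$ is connected and $P$ is not
torsion. Put
\[
 \delta_1=\sqrt{\delta_0\eps},\qquad C''=\{\delta_1\leq|w|<\delta_0\}\subset C' .
\]
We claim that
\begin{equation}\label{eq:shell}
 \int_{C''}\big|\nabla\log|w|\big|^2\ll D .
\end{equation}

Torsion sections have constant Betti coordinates, so the real coordinates $(a,b)$ of $w$
have the same derivatives as $x$. Outside the cusps this gives
$|\nabla\log|w||\ll1+\|\nabla x\|/|w|$, with respect to a fixed smooth metric on $B$.
The contribution to \eqref{eq:shell} is $O(D+D\eps^2/\delta_1^2)=O(D)$.

In a cusp, the Cauchy--Riemann equations and \eqref{eq:normb} give
\[
 |\nabla w|\ll|\nabla(Yb)|\ll y|\nabla b_1|+|\nabla b_2|+|b_1|+e^{-2\pi y}|b|
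 \ll y|\nabla b_1|+\|\nabla x\|+|w|/y .
\]
The derivatives of the metric are $O(e^{-2\pi y})$. So on $C''$,
\[
 \big|\nabla\log|w|\big|^2\ll\delta_1^{-2}\big(y^2|\nabla b_1|^2+\|\nabla x\|^2\big)
 +y^{-2}.
\]
On $C'$ we have $y|b_1|\ll\delta_0$, and the coordinates of a torsion point of order at
most $R$ are fractions of denominator at most $R$. Thus Lemma~\ref{lem:tube} applies
with $\delta$ a constant multiple of $\delta_0$. The contribution of the cusp is
$O(D\delta_0\eps/\delta_1^2+D)=O(D)$, which proves \eqref{eq:shell}.

\textbf{Step 3} (Integration). Put $H=\log(\delta_0/\delta_1)$, which is large if $c$
is small. Choose a smooth concave nondecreasing function $\chi\leq0$ on $\RR$ with
$\chi'=1$ on $(-\infty,\log\delta_1]$, with $\chi=0$ on $[\log(\delta_0/2),\infty)$, and
with $|\chi''|\ll1/H$. Define $\Phi=\chi(\log|w|)$ on $C'$ and $\Phi=0$ on the rest of
$C^\circ$. By \eqref{eq:curv} and \eqref{eq:shell},
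\[
 \Delta\Phi\geq\mathbf 1_{\{|w|<\delta_1\}}\,\pi^*\beta-\mu_-
 \qquad\text{on }C^\circ,
\]
where $\mu_-$ is a positive measure of mass $O(D/H)$. Near a point of
$C\smallsetminus C^\circ$, the sum of $\Phi$ and a logarithmic potential of $\mu_-$ is
subharmonic and bounded above, so it extends subharmonically across that point. Hence
the inequality holds on the compact curve $C$, where $\Delta\Phi$ has total mass zero.
We conclude that
\[
 \int_{\{|w|<\delta_1\}}\pi^*\beta\ll D/H .
\]
If $c$ is small then $\eps/\delta_1$ is small, and the set $\{|w|<\delta_1\}$ contains
every point of $\Omega$ with $\dist(x,\TT_R)\leq\eps$. Since
$H=\frac12\log(c_0/\eps R^2)$, the proposition follows.
\end{proof}

\subsection{A Diophantine Property of the Conjugates}

We next pass from torsion points to rational values of a single linear form. One cannot
simply multiply the denominators of $2g$ independent forms, since the resulting loss
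would cancel the factor $1/g$ in our exponent. Instead we use the three-term relations
supplied by unipotent monodromy to show that the denominators nearly coincide.

For $\theta>0$ and an integer $n\geq2$, set
\begin{equation}\label{eq:param}
 \eps=n^{-3-2\theta},\qquad \rho=n^{-2-\theta}.
\end{equation}
For $\eta\in\Lambda^*$ and $\delta>0$, let
\[
 E(\eta,\delta)=\{\omega\in\Omega:\ \langle q\,\eta(x(\omega))\rangle\leq\delta
 \text{ for some integer }1\leq q\leq n\}.
\]

\begin{prop}\label{prop:dioph}
Assume the hypothesis of Lemma~\ref{lem:hodge}. Fix $\theta,\kappa>0$ and a nonzero
$\eta\in\Lambda^*$. For all sufficiently large $n$, every generating point with
$\hh(P)\leq\eps^2$ satisfies $\mu(E(\eta,\rho))<\kappa$.
\end{prop}

\begin{proof}
Let $W\subset V^*$ be the smallest subspace that contains $\eta$ and is stable under
right composition with $\cN$. By Lemma~\ref{lem:hodge}(ii), its annihilator belongs to
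an abelian subvariety. Let $A'\neq0$ be the quotient of $A$ by this subvariety. Its Betti
torus is $\TT'=\operatorname{Hom}(W\cap\Lambda^*,\RR/\ZZ)$, and it satisfies the
assumption of Proposition~\ref{prop:repulsion} by Lemma~\ref{lem:hodge}(i). The image
$P'$ of a generating point $P$ is a non-torsion multisection of $A'$ on the same curve
$C$. It has height $O(\eps^2)$, and its Betti coordinate $x'$ is the image of $x$.

Concatenating finitely many words in $\cN$, we find $N_1,\dots,N_k\in\cN$ such that the
forms $\eta N_{i_1}\cdots N_{i_l}$, with $l\geq0$ and $i_1<\dots<i_l$, span $W$. For
$j\in\ZZ^k$ put
\[
 \gamma_j=(1+j_1N_1)\cdots(1+j_kN_k)\in\Gamma,\qquad \eta_j=\eta\circ\gamma_j .
\]
The map $j\mapsto\eta_j$ is affine in each variable. So its values on any product of $k$
sets, each with at least two elements, span $W$.

Choose $s\geq3$ with $(s/(s-1))^k\leq1+\theta/8$. By a theorem of Erd\H{o}s \cite{Erd},
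there is $J$ such that every subset of $\{1,\dots,J\}^k$ of density at least $\kappa/2$
contains a product of $k$ sets of size $s$. None of these choices depends on $n$ or $P$.

Suppose that $\mu(E(\eta,\rho))\geq\kappa$. For $j\in\{1,\dots,J\}^k$, let $\sigma$ be
given by Lemma~\ref{lem:transport}(i) for $\gamma_j$. By Chebyshev's inequality,
$\langle\eta(x\circ\sigma)-\eta_j(x)\rangle\leq\rho/n$ outside a set of measure
$O(n^2\eps^2/\rho^2)=O(n^{-2\theta})$. Thus $\mu(E(\eta_j,2\rho))\geq3\kappa/4$ for all
these $j$ when $n$ is large. Consequently there is a set of $\omega$ of measure at least
$\kappa/4$ for which $\{j:\omega\in E(\eta_j,2\rho)\}$ has density at least $\kappa/2$.

Take such an $\omega$, a product set $I$ with sides of size $s$ inside this set of
indices, and a lift $\tilde x\in V_\RR$ of $x(\omega)$. For large $n$ we have
$6J\rho n^2<1$, so Lemma~\ref{lem:grid} applies to $\alpha(j)=\eta_j(\tilde x)$. It gives
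an integer $d\ll n^{1+\theta/8}$ such that $\eta_j(\tilde x)$ is within $2\rho$ of
$d^{-1}\ZZ$ for every $j\in I$. Select a basis of $W$ from these $\eta_j$. Only finitely
many bases can occur, so the lattice it spans has bounded index in $W\cap\Lambda^*$. It
follows that $x'(\omega)$ is within $O(\rho)$ of a torsion point of order $O(d)$.

Put $R=n^{1+\theta/4}$, and let $\eps'$ be a sufficiently large constant multiple of
$\rho$. For large $n$ we have shown that $\hh(P')\leq\eps'^2$ and
\[
 \mu\{\dist(x',\TT'_R)\leq\eps'\}\geq\kappa/4 .
\]
But $\eps'R^2\ll n^{-\theta/2}$, so Proposition~\ref{prop:repulsion} bounds the left
side by $O(1/\log n)$. This is a contradiction for large $n$.
\end{proof}

\section{Proof of the Height Inequality}\label{sec:proof}

Let $r\geq1$. We say that $A$ is \textit{$r$-degenerate} if every nonzero abelian
subvariety of $A_{\Kbar}$ has positive toric rank at some place where $A$ itself has
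toric rank at most $r$. Places are taken here in any finite extension of $K$ over which
the subvariety is defined.

\begin{thm}\label{thm:main}
Let $A/K$ be an $r$-degenerate abelian variety of dimension $g\geq1$, and put
$m=\lceil2g/r\rceil$. For every $\theta>0$ there is a constant $c>0$ such that
\[
 \hh(P)\geq c\,\deg(P)^{-6/m-\theta}
\]
for all generating points $P\in A(\Kbar)$.
\end{thm}

A geometrically simple variety with a place of toric rank $r\geq1$ is $r$-degenerate,
and its non-torsion points are generating. Moreover $r<g/3$ implies $m\geq7$. So
Theorem~\ref{thm:simple} is a consequence of Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Make the base change of section~\ref{sec:betti}, and let $\Sigma$ be the set of places
with $1\leq r_v\leq r$. Then Lemma~\ref{lem:hodge} applies. The images of the elements
of $\cN$ span $V$ and have dimension at most $r$. Since $(m-1)r<2g$, we can choose
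$N_1,\dots,N_m\in\cN$ so that $\im N_i$ is not contained in $\sum_{l<i}\im N_l$. Choose
$\xi_i\in\Lambda^*$ with
\begin{equation}\label{eq:triangular}
 \xi_iN_l=0\quad(l<i),\qquad \eta_i:=\xi_iN_i\neq0 ,
\end{equation}
and a constant $c_1>0$ such that $2mc_1|\xi_i|\leq1$ for all $i$.

Let $n$ be large, define $\eps$ and $\rho$ by \eqref{eq:param}, and let $P$ be a
generating point of degree $D$ with $\hh(P)\leq\eps^2$. We claim that
\begin{equation}\label{eq:count}
 D\geq n^m/2 .
\end{equation}

Let $\sigma_i$ be the sheet permutation given by Lemma~\ref{lem:transport}(ii) for $N_i$
and $n$. Choose $\omega\in\Omega$ according to $\mu$, and independently choose
$j\in\{1,\dots,n\}^m$ uniformly. Define points in the fiber of $\pi$ through $\omega$ by
\[
 \omega_m=\omega,\qquad \omega_{i-1}=\sigma_i^{j_i}(\omega_i)\quad(i=m,\dots,1).
\]
Each $\omega_i$ has law $\mu$ and is independent of $j_i$. Call $(\omega,j)$
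\textit{good} if, for $i=1,\dots,m$,
\begin{itemize}
\item[(a)] $\dist\big(x(\omega_{i-1}),\,x(\omega_i)+j_iN_ix(\omega_i)\big)\leq c_1\rho$,
and
\item[(b)] $\omega_i\notin E(\eta_i,\rho)$.
\end{itemize}
By Lemma~\ref{lem:transport}(ii), condition (a) fails with probability
$O(n^2\eps^2\rho^{-2}\log n)=O(n^{-2\theta}\log n)$. By Proposition~\ref{prop:dioph},
condition (b) fails for a given $i$ with probability less than $1/4m$ once $n$ is large.
So for $n\geq n_0$, with $n_0$ independent of $P$, there is an $\omega$ such that
$(\omega,j)$ is good for at least $n^m/2$ values of $j$.

We show that these values of $j$ give distinct endpoints $\omega_0$. Take two of them,
$j\neq j'$, and let $i$ be the largest index with $j_i\neq j_i'$. The two sequences then
share the point $\omega_i$. Apply $\xi_i$ to the steps $i,i-1,\dots,1$. By (a) and
\eqref{eq:triangular},
\[
 \big\langle\,\xi_i(x(\omega_0))-\xi_i(x(\omega_i))-j_i\,\eta_i(x(\omega_i))\,
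 \big\rangle\leq mc_1|\xi_i|\rho\leq\rho/2 ,
\]
and likewise for $j'$. Equal endpoints would give
$\langle(j_i-j_i')\,\eta_i(x(\omega_i))\rangle\leq\rho$, contrary to (b). A fiber of
$\pi$ has at most $D$ points, so \eqref{eq:count} is proved.

Finally, let $P$ be any generating point, of degree $D$, and take
$n=\max\{n_0,\lfloor(2D)^{1/m}\rfloor+1\}$. Then \eqref{eq:count} fails, and therefore
\[
 \hh(P)>n^{-6-4\theta}\gg D^{-(6+4\theta)/m}.
\]
As $\theta>0$ was arbitrary, this proves the theorem.
\end{proof}

\section{Corollaries of the Height Inequality}\label{sec:cor}

We first record the resulting case of Lehmer's conjecture, for arbitrary non-torsion
points.

\begin{cor}
Let $A/K$ be an abelian variety with no isotrivial factor. Suppose that each simple
factor $A'$ of $A_{\Kbar}$ either has potentially good reduction everywhere, or has a
place whose toric rank is positive and less than $\frac13\dim A'$. Then there is $c>0$
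such that $\hh(P)\geq c/\deg(P)$ for all non-torsion $P\in A(\Kbar)$.
\end{cor}

\begin{proof}
After a finite extension, $A$ is semistable and isogenous to a product of geometrically
simple varieties. The image $P'$ of $P$ in one of the factors $A'$ is not torsion, and
it satisfies $\hh(P')\ll\hh(P)$ and $\deg(P')\leq\deg(P)$. If $A'$ degenerates, apply
Theorem~\ref{thm:simple}. Otherwise $A'$ extends to an abelian scheme over $B$, and
$\deg(P')\hh(P')$ is the degree of the pullback of a rigidified symmetric line bundle.
It is thus an integer, and it is positive by the Lang--N\'eron theorem.
\end{proof}

The theorem also applies when the monodromy group is far from Zariski dense in the
symplectic group. Here are two instances.

\begin{cor}
Let $E_1,\dots,E_g$ be elliptic curves over $K$ such that each $j(E_i)$ has a pole at
which the other $j$-invariants are regular. For every $\theta>0$ there is $c>0$ such
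that, for all non-torsion points $P_i\in E_i(\Kbar)$,
\[
 \hh(P_1)+\dots+\hh(P_g)\geq c\,[K(P_1,\dots,P_g):K]^{-3/g-\theta}.
\]
\end{cor}

\begin{proof}
The $E_i$ are pairwise non-isogenous over $\Kbar$, so the abelian subvarieties of their
product are the partial products. Hence the product is $1$-degenerate and
$(P_1,\dots,P_g)$ is generating.
\end{proof}

\begin{cor}
Let $p$ be a prime and let $X/K$ be a cyclic cover of the line of degree $p$, with
$k\geq5$ branch points. Suppose that the Jacobian $A$ of $X$ is geometrically simple.
Suppose also that at some place exactly two branch points collide, and that their local
monodromies are inverse to each other. Then
$\hh(P)\gg_\theta\deg(P)^{-6/(k-2)-\theta}$ for non-torsion $P\in A(\Kbar)$. In
particular, Lehmer's conjecture holds for $A$ if $k\geq9$.
\end{cor}

\begin{proof}
We have $2g=(p-1)(k-2)$. At the given place, the limiting admissible cover consists of
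two smooth components meeting in $p$ points. So the toric rank is $p-1$, and $m=k-2$.
\end{proof}

The exponent $6/m$ has two sources. Lemma~\ref{lem:grid} requires progressions of length
$n$ to be known with precision about $n^{-2}$, whereas Lemma~\ref{lem:transport} gives
precision about $n\eps$. This limits $n$ to $\eps^{-1/3}$. In addition, each step uses
only one progression in a space of $r$ vanishing cycles. When $r=g$, the theorem gives
only the exponent $3+\theta$, and further ideas are needed to reach
\eqref{eq:lehmer}.

\section{Appendix}\label{sec:app}

\begin{lem}\label{lem:grid}
Let $I=I_1\times\dots\times I_k\subset\{1,\dots,J\}^k$, where each $I_i$ has $s\geq3$
elements. Let $\alpha:I\to\RR$ be affine in each variable separately. Suppose that
$3J\delta n^2<1$, and that for each $j\in I$ there is an integer $1\leq q_j\leq n$ with
$\langle q_j\alpha(j)\rangle\leq\delta$. Then there is a positive integer
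\[
 d\leq\big((J!)^k\,n\big)^{(s/(s-1))^k}
\]
such that every $\alpha(j)$ is within $\delta$ of $d^{-1}\ZZ$.
\end{lem}

\begin{proof}
Choose $a_j\in q_j^{-1}\ZZ$ with $|\alpha(j)-a_j|\leq\delta/q_j$. Let $j,j',j''$ be
distinct points of $I$ on a line parallel to an axis, with varying coordinates
$h,h',h''$. The expression
\[
 (h'-h'')\,a_j+(h''-h)\,a_{j'}+(h-h')\,a_{j''}
\]
vanishes when $a$ is replaced by $\alpha$. Its product with $q_jq_{j'}q_{j''}$ is
therefore an integer of absolute value at most $3J\delta n^2<1$. So the expression is
zero.

Let $d_j\leq n$ be the denominator of $a_j$ in lowest terms, and let $d$ be the least
common multiple of the $d_j$. Fix a prime $p$, and put $e_j=v_p(d_j)$. The relation just
proved gives
\[
 e_j\leq\max(e_{j'},e_{j''})+v_p(J!).
\]
Thus on each axis-parallel line through $j$, at most one point $j'$ has
$e_{j'}<e_j-v_p(J!)$. Start from a point with $e_j=v_p(d)$ and vary the $k$ coordinates
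in turn. We obtain at least $(s-1)^k$ distinct points with
$e_j\geq v_p(d)-k\,v_p(J!)$. Hence
\[
 (s-1)^k\,v_p(d)\leq\sum_{j\in I}\big(e_j+k\,v_p(J!)\big).
\]
Multiplying by $\log p$ and summing over all primes gives
$d^{(s-1)^k}\leq((J!)^kn)^{s^k}$.
\end{proof}

\end{document}
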